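# Any even number of interacting spins: singlet ground state, correlation functions, and entanglement of the $J$–$J_2$ ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ spins-1/2 on a ring, with nearest-neighbor exchange $J$ and competing next-nearest-neighbor exchange $J_2=\alpha J$. For every even $N$, $J>0$ and $0\le\alpha<1/2$, we prove that the ground state is a nondegenerate singlet of momentum $N\pi/2$. This extends the Marshall–Lieb–Mattis singlet theorem to the frustrated ring, and the endpoint $1/2$ is optimal. Throughout this range, the leading Schmidt multiplet of any block has the smallest possible spin. At the ferromagnetic transition, $\alpha=-1/4$, we obtain the whole Schmidt spectrum of the singlet ground state in closed form. Its entropy is $\frac32\ln N$ plus an explicit function of the block fraction.

## I. Introduction

Level crossings in small clusters are a common guide to quantum phase transitions. Such a guide is reliable only if the crossings, and the quantum numbers between them, survive as the cluster grows. For unfrustrated antiferromagnets this is ensured by the theorems of Marshall and of Lieb and Mattis [1,2]. Frustration removes the sign property on which those theorems rest.

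The simplest example is a ring of $N=2n\ge4$ spins-1/2 with Hamiltonian ($\hbar=1$)

$$
\mathcal H=J\,[K_1+\alpha K_2],\qquad K_r=\sum_{i=1}^N\mathbf S_i\cdot\mathbf S_{i+r},
\tag{1}
$$

where $J_2=\alpha J\ge0$. Dos Santos, Oliveira and Costa [3] solved $N=4$ by adding angular momenta. They found a nondegenerate singlet for $0<\alpha<1/2$, level crossings at $\alpha=1/2$ and $\alpha=-1/4$, and the entanglement of each ground state. Li and Wu [4] recently treated $N=6$ and $8$.

For general $N$, the ground states are known at $\alpha=0$ [1,2], at the Majumdar–Ghosh point $\alpha=1/2$ [5,6], and for $-1/4\le\alpha<0$ [7–10]. For $0<\alpha<1/2$, a unique singlet is seen numerically and is the starting point of level spectroscopy [11,12], but we know of no proof valid for all $N$. Marshall's argument fails for every $\alpha>0$ [13]. The singlet theorems for reflection-symmetric frustrated systems [14,15] do not cover Eq. (1).

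Here we give such a proof. The closest earlier work is that of Nakamura [16], who removed the Monte Carlo sign problem of this chain by combining a dimer basis with the Kennedy–Tasaki transformation (see also Ref. [17]). The basis used below is a form of his, and Kennedy [18] combined that transformation with the Perron–Frobenius theorem for spin-1 chains. On a ring, however, the basis removes the signs in only one of four symmetry sectors. Our new step is to show that this sector lies strictly below the others, by using the two dimer patterns in succession. We then extend the analysis of block entanglement in Ref. [3] to all even $N$.

Section II determines the ground state, and Sec. III draws consequences for correlation functions. Section IV treats entanglement, Sec. V comments on open chains, and Sec. VI concludes. Two appendices contain the construction of the basis and a large-$N$ limit.

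## II. The spectrum

### A. Bond operators and symmetry sectors

It costs nothing to allow site-dependent real couplings,

$$
\mathcal H=\sum_{i=1}^N\left[u_i\,\mathbf S_i\cdot\mathbf S_{i+1}+v_i\,\mathbf S_{i-1}\cdot\mathbf S_{i+1}\right].
\tag{2}
$$

We call $(i,i+1)$ *bond $i$*. The condition we need on this bond is

$$
u_i\ge|v_i|+|v_{i+1}|.
\tag{3}
$$

For Eq. (1) with $J>0$, it holds strictly on all bonds when $\alpha<1/2$.

Regard $G=\{0,x,y,z\}$ as the group $\mathbb Z_2\times\mathbb Z_2$, with $x+y=z$. Put $\chi(\mu,\nu)=-1$ if $\mu$ and $\nu$ are nonzero and distinct, and $\chi(\mu,\nu)=1$ otherwise. In terms of Pauli matrices, define $g_i^0=1$ and $g_i^\mu=-\sigma_i^\mu\sigma_{i+1}^\mu$ for $\mu\neq0$. Then

$$
g_i^\mu g_i^\nu=g_i^{\mu+\nu},\qquad
g_i^\mu g_{i+1}^\nu=\chi(\mu,\nu)\,g_{i+1}^\nu g_i^\mu,
\tag{4}
$$

and operators on disjoint bonds commute. Since $g^\mu_{i-1}g^\mu_i=\sigma^\mu_{i-1}\sigma^\mu_{i+1}$,

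$$
-4\mathcal H=\sum_i\sum_{\mu\ne0}\left[u_i\,g_i^\mu-v_i\,g_{i-1}^\mu g_i^\mu\right].
\tag{5}
$$

Let $\mathbf S_T$ be the total spin. The rotations by $\pi$,

$$
U^\mu=e^{i\pi S_T^\mu}=\prod_{i\ \rm odd}g_i^\mu=\prod_{i\ \rm even}g_i^\mu ,
\tag{6}
$$

commute with every bond operator. They split the state space into four *sectors* $c\in G$, on which $U^\mu=\chi(\mu,c)$.

To *twist* bond $i$ by $c\neq0$ means to replace $g_i^\mu$ by $\chi(\mu,c)g_i^\mu$ everywhere in Eq. (5). Fix $c\ne0$. Let $\mathcal H_I$ be the Hamiltonian with the bonds in a set $I$ twisted by $c$, and let $\mathcal E_I$ be its lowest energy *in sector 0*.

Conjugation by $\sigma_1^c$ multiplies $g_N^\mu$, $g_1^\mu$ and $U^\mu$ by $\chi(\mu,c)$, and fixes the other bond operators. Therefore

$$
\mathcal H\text{ in sector }c\ \text{ is unitarily equivalent to }\ \mathcal H_{\{N,1\}}\text{ in sector }0 .
\tag{7}
$$

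One of these two twisted bonds is even and the other is odd. We shall remove the twists one at a time.

### B. A unique singlet

Let $|D\rangle$ be the product of singlets on the odd bonds. For $a\in G^n$, set

$$
|a\rangle=\prod_{j=1}^n g_{2j}^{a_j}\,|D\rangle .
\tag{8}
$$

Identify $a$ with $a+(\mu,\dots,\mu)$ for each $\mu$. These vectors then form an orthonormal basis of sector 0, in which (Appendix A)

$$
g_{2j}^\mu|a\rangle=|a+\mu\delta_j\rangle,\qquad
g_{2j-1}^\mu|a\rangle=\chi(\mu,a_{j-1}+a_j)\,|a\rangle .
\tag{9}
$$

Here $\mu\delta_j$ has entry $\mu$ at position $j$ and zero elsewhere. Thus even bonds permute the basis and odd bonds are diagonal.

Each second-neighbor term in Eq. (5) contains exactly one even bond. Collecting the terms by their even bond gives

$$
-4\mathcal H_I|a\rangle=d(a)|a\rangle+\sum_{j}\sum_{\mu\ne0}s_{j\mu}\,\gamma_{j\mu}(a)\,|a+\mu\delta_j\rangle,
\qquad
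\gamma_{j\mu}(a)=u_{2j}\pm v_{2j}\pm v_{2j+1}.
\tag{10}
$$

The sign $s_{j\mu}$ is $\chi(\mu,c)$ if $2j\in I$, and $1$ otherwise. The real number $d(a)$ and the signs inside $\gamma_{j\mu}(a)$ depend on $I$ only through its odd bonds. Condition (3) on bond $2j$ gives $\gamma_{j\mu}\ge0$, and its strict form gives $\gamma_{j\mu}>0$.

**Lemma.** *Suppose that (3) holds on all even bonds, and let $I$ contain only odd bonds.*

*(i) If (3) is strict on all even bonds but at most one, the lowest level of $\mathcal H_I$ in sector 0 is nondegenerate. Its eigenvector has strictly positive components in the basis (8).*

*(ii) For any even bond $b$, $\mathcal E_{I\cup\{b\}}\ge\mathcal E_I$. The inequality is strict if (3) is strict on all even bonds.*

*The same statements hold with "even" and "odd" interchanged, in the basis shifted by one site.*

*Proof.* (i) The matrix (10) is real and symmetric, with nonnegative off-diagonal entries. Because $a$ is defined modulo constants, moves at any $n-1$ of the positions $j$ connect all basis vectors. The matrix is therefore irreducible, and the Perron–Frobenius theorem applies.

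(ii) Let $\psi$ be a real normalized lowest eigenvector of $\mathcal H_{I\cup\{b\}}$ in sector 0, and let $\phi(a)=|\psi(a)|$. The two matrices differ only through the signs $s_{j\mu}$, so

$$
\mathcal E_{I\cup\{b\}}=\langle\psi|\mathcal H_{I\cup\{b\}}|\psi\rangle
\ \ge\ \langle\phi|\mathcal H_I|\phi\rangle\ \ge\ \mathcal E_I .
$$

Suppose that all $\gamma_{j\mu}>0$ and that both inequalities are equalities. The second equality and (i) show that $\psi$ has no zero component. The first then requires $s_{j\mu}\psi(a)\psi(a+\mu\delta_j)>0$ for every move. The $n-1$ untwisted positions force $\psi$ to have a single sign. A move at bond $b$ with $\chi(\mu,c)=-1$ contradicts this.

The interchanged statements follow by relabeling the sites. ∎

Now assume (3) on all bonds, strictly on the even ones. Apply part (ii) first to the even bond $N$, and then, in the shifted basis, to the odd bond $1$:

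$$
\mathcal E_{\{N,1\}}>\mathcal E_{\{1\}}\ge\mathcal E_\varnothing .
\tag{11}
$$

By Eq. (7), every sector $c\neq0$ lies strictly above the lowest level of sector 0. That level is nondegenerate by part (i). A nondegenerate level of a rotation-invariant Hamiltonian has $S_T=0$. We have proved our main result.

**Theorem 1.** *Let $N\ge4$ be even. If (3) holds on every bond, and strictly on all even bonds or on all odd bonds, the ground state $|\Psi\rangle$ of Eq. (2) is a nondegenerate singlet. In particular, for Eq. (1) with $J>0$ and $0\le\alpha<1/2$ the ground state is a nondegenerate singlet, and its phase can be chosen so that $\langle a|\Psi\rangle>0$ for all $a$.*

### C. Momentum, and the crossing at $\alpha=1/2$

Return to Eq. (1), and let $T$ be the translation by one site. The state $|D'\rangle=(-1)^nT|D\rangle$ is the product of singlets on the even bonds. Appendix A shows that it has positive components in the basis (8), and that $\langle D'|D\rangle=\eta\equiv2^{1-n}$.

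By uniqueness, $T|\Psi\rangle=\tau|\Psi\rangle$ for some phase $\tau$. Then

$$
\langle D|\Psi\rangle=(-1)^n\tau\,\langle D'|\Psi\rangle .
$$

Both overlaps are positive, so $\tau=(-1)^n$. The momentum is $N\pi/2$ modulo $2\pi$.

At $\alpha=1/2$ the ground energy is $-3NJ/8$, and the ground space is spanned by $|D\rangle$ and $|D'\rangle$ [5,6]. The combinations $|D\rangle\pm|D'\rangle$ have $T=\pm(-1)^n$, and Appendix A gives

$$
\langle K_2\rangle_\pm=\pm\frac{3N}{4}\,\frac{\eta}{1\pm\eta}.
\tag{12}
$$

These are the slopes of $E/J$ for the two levels, which therefore cross. Hence, for every even $N$, *the first ground-state level crossing on the antiferromagnetic side occurs exactly at $\alpha=1/2$*. The range in Theorem 1 cannot be enlarged.

### D. The transition at $\alpha=-1/4$

For $-1/4<\alpha<0$ the ground states form the ferromagnetic multiplet [7]. At $\alpha=-1/4$ they are joined by exactly one singlet [8–10],

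$$
|\Phi\rangle=\sum_{\text{pairings}}\ \prod_{(i<j)}\left(|\!\uparrow_i\downarrow_j\rangle-|\!\downarrow_i\uparrow_j\rangle\right),
\qquad T|\Phi\rangle=-|\Phi\rangle .
\tag{13}
$$

The sum runs over all partitions of the sites into pairs. Let $f(w)$ be the amplitude of an Ising configuration $w$ in $|\Phi\rangle$.

Li and Wu [4] conjectured that, among the Bloch states built from single configurations, the one with $n$ consecutive down spins has the largest weight in $|\Phi\rangle$. This can be proved as follows.

For $n$ up and $n$ down spins, $f(w)$ is a sum of $n!$ terms $\pm1$, one for each matching of up spins to down spins. If $w$ contains a subsequence $\uparrow\downarrow\uparrow\downarrow$ or $\downarrow\uparrow\downarrow\uparrow$, exchanging partners among these four sites reverses the sign of a term. Then $|f(w)|<n!$. Every other $w$ is a translate of $\uparrow^n\downarrow^n$, for which $|f|=n!$.

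The weight of a Bloch state is proportional to $f(w)^2$ times the number of distinct translates of $w$. That number is at most $N$, and it equals $N$ for $\uparrow^n\downarrow^n$. This proves the conjecture for all even $N$.

## III. Spin-spin correlation functions

Let $J>0$ and $0\le\alpha<1/2$, and put $\mathscr S(r)=\langle\mathbf S_i\cdot\mathbf S_{i+r}\rangle=\langle K_r\rangle/N$.

By Theorem 1 the ground energy $E(\alpha)$ is analytic. It is also concave, being a minimum of affine functions. We have $E/NJ=\mathscr S(1)+\alpha\mathscr S(2)$, and the Hellmann–Feynman theorem gives $E'/NJ=\mathscr S(2)$. It follows that $\mathscr S(2)$ is nonincreasing in $\alpha$, and that $\partial_\alpha\mathscr S(1)=-\alpha\,\partial_\alpha\mathscr S(2)\ge0$.

As $\alpha\to1/2$, the known momentum forces $|\Psi\rangle$ to approach the normalized state $|D\rangle+|D'\rangle$. Equation (12) then gives

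$$
\mathscr S(1)\le-\frac38-\frac{3}{2^{n+2}+8},\qquad
\mathscr S(2)\ge\frac{3}{2^{n+1}+4}>0 .
\tag{14}
$$

Second neighbors thus stay positively correlated, against their own coupling, up to the crossing. For $N=4$ both bounds are equalities and give the four-spin values $-1/2$ and $1/4$.

The sign rule in Theorem 1 also controls multi-spin correlations. A product of even-bond operators permutes the basis (8), so its expectation in $|\Psi\rangle$ is positive. By translation, the same holds for odd bonds. For any distinct bonds $i_1,\dots,i_k$ of equal parity and any axes $\mu_1,\dots,\mu_k$,

$$
(-1)^k\Big\langle\prod_{l=1}^k S_{i_l}^{\mu_l}S_{i_l+1}^{\mu_l}\Big\rangle>0 .
\tag{15}
$$

## IV. Entanglement

We divide the ring into a block of $\ell$ consecutive sites and its complement, with $1\le\ell\le N-1$. Let $\tilde\rho$ be the reduced density operator of the block, and $S(\ell)$ its von Neumann entropy. For $N=4$ this covers the partitions (1)-(234) and (12)-(34) of Ref. [3].

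### A. Blocks for $0\le\alpha<1/2$

Take the block $\{2,\dots,\ell+1\}$. It contains $k=\lfloor\ell/2\rfloor$ even bonds. For $b\in G^k$ let $g^b=\prod_{j=1}^kg_{2j}^{b_j}$, and let $\Pi$ project onto singlets on all odd bonds inside the block. Define

$$
X_{bb'}=\Pi\,g^b\tilde\rho\,g^{b'}\Pi,\qquad
M_{bb'}={\rm Tr}\,X_{bb'}=\langle\Psi|g^{b'}\Pi g^b|\Psi\rangle .
\tag{16}
$$

In the basis (8), $g^b$ is a permutation, $\Pi$ is a nonzero diagonal projector, and $\Psi$ is positive. Hence every entry $M_{bb'}$ is strictly positive. Since $\Psi$ is a singlet, $X_{bb'}$ commutes with the operators $R^\mu=\prod_{i\in\rm block}\sigma_i^\mu$.

*Odd $\ell$.* The range of $\Pi$ is the state space of spin 2, on which $R^\mu=\pm\sigma_2^\mu$. Thus $X_{bb'}=\frac12M_{bb'}\Pi$. The $4^k$ subspaces $g^b\,{\rm Ran}\,\Pi$ have distinct odd-bond eigenvalues. They are therefore orthogonal, and they fill the block space. Consequently $\tilde\rho$ is unitarily equivalent to $\frac12M\otimes\mathbb 1_2$.

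*Even $\ell$.* The range of $\Pi$ is the state space of the two end spins. Their four Bell states have distinct joint eigenvalues of the $R^\mu$, so $X_{bb'}$ is diagonal in that basis. Let $\Omega\in{\rm Ran}\,\Pi$ be one half of the sum of these four states. Then

$$
\langle\Omega|X_{bb'}|\Omega\rangle=\tfrac14M_{bb'},\qquad\langle\Omega|R^\mu|\Omega\rangle=0\quad(\mu\ne0).
$$

The $4^k$ vectors $g^b\Omega$ form an orthonormal basis. Indeed, two of them differ in an odd-bond eigenvalue unless $b+b'=(\mu,\dots,\mu)$, and in that case $g^bg^{b'}=\pm R^\mu$. In this basis $\tilde\rho=\frac14M$.

By the Perron–Frobenius theorem, the largest eigenvalue of $M$ is simple. Since $\tilde\rho$ is rotation invariant, we obtain:

**Theorem 2.** *For even $N$, $J>0$ and $0\le\alpha<1/2$, the largest eigenvalue of $\tilde\rho$ belongs to a single singlet if $\ell$ is even, and to a single doublet if $\ell$ is odd.*

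For $N=4$ and $\ell=2$, $M$ has diagonal entries $1$ and off-diagonal entries $2/3$. This gives the eigenvalues $3/4$ and $1/12$ (threefold) found in Ref. [3].

### B. Blocks at $\alpha=-1/4$

For the state (13), the whole Schmidt spectrum can be found. Consider polynomials in two variables $p,q$ with the Fock inner product, so that $p^\dagger=\partial_p$, $q^\dagger=\partial_q$, and the constant $1$ is the vacuum. Put

$$
L_\uparrow=p+\partial_q,\qquad L_\downarrow=q-\partial_p .
\tag{17}
$$

The only nonzero contractions are $\langle L_\uparrow L_\downarrow\rangle=1$ and $\langle L_\downarrow L_\uparrow\rangle=-1$. Wick's theorem therefore gives

$$
f(w)=\langle1|L_w|1\rangle,\qquad L_w\equiv L_{w_1}\cdots L_{w_N}.
\tag{18}
$$

Let $F_m$ project onto the homogeneous polynomials of degree $m$, with $F_{-1}=0$. These carry spin $m/2$, and $(L_\uparrow,L_\downarrow)$ transforms as a spinor. We claim that

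$$
\sum_{s=\uparrow,\downarrow}L_sF_mL_s^\dagger=\sum_{s=\uparrow,\downarrow}L_s^\dagger F_mL_s=(m+1)(F_{m+1}+F_{m-1}).
\tag{19}
$$

In either sum the mixed terms cancel, because $pF_mq=qF_mp$ and $\partial_pF_m\partial_q=\partial_qF_m\partial_p$. The remaining terms are $F_{m+1}(p\partial_p+q\partial_q)$ and $F_{m-1}(\partial_pp+\partial_qq)$. They give Eq. (19).

Iterating over words $w$ of length $\ell$,

$$
\sum_{|w|=\ell}L_wF_0L_w^\dagger=\sum_{|w|=\ell}L_w^\dagger F_0L_w=\sum_m r_\ell(m)F_m,
\tag{20}
$$

where $r_0(m)=\delta_{m0}$ and $r_{\ell+1}(m)=m\,r_\ell(m-1)+(m+2)\,r_\ell(m+1)$. Differentiation acts on the functions $\tan^m t\,\sec^2t$ by this same recursion, so

$$
r_\ell(m)=\frac{d^\ell}{dt^\ell}\left[\tan^m t\,\sec^2t\right]_{t=0}.
\tag{21}
$$

In particular, $\langle\Phi|\Phi\rangle=r_N(0)$ is a tangent number: $16,\,272,\,7936,\dots$ for $N=4,6,8,\dots$. The value $272$ agrees with Ref. [4].

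By Eq. (18), the coefficient matrix of the bipartition factorizes as $BC$. The rows of $B$ are $\langle1|L_w$ with $|w|=\ell$, and the columns of $C$ are $L_{w'}|1\rangle$ with $|w'|=N-\ell$. The nonzero eigenvalues of $BCC^\dagger B^\dagger$ are those of $(B^\dagger B)(CC^\dagger)$, and Eq. (20) gives both factors. This proves the first part of the next theorem. The second part is proved in Appendix B.

**Theorem 3.** *For every even $N$, the nonzero eigenvalues of $\tilde\rho$ in the normalized state (13) are*

$$
\lambda_m=\frac{r_\ell(m)\,r_{N-\ell}(m)}{r_N(0)},\qquad 0\le m\le\min(\ell,N-\ell),\quad m\equiv\ell\pmod 2 .
\tag{22}
$$

*Each belongs to one multiplet of spin $m/2$. If $\ell=\lfloor\theta N/\pi\rfloor$ with $0<\theta<\pi$ fixed, then as $N\to\infty$*

$$
S(\ell)=\frac32\ln N+\frac12\ln\frac{e\,A(\theta)A(\pi-\theta)\sin^2\theta}{2\pi^3}+o(1),
\qquad A(\theta)=\sin\theta-\theta\cos\theta .
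\tag{23}
$$

For $N=4$ and $\ell=2$, Eq. (22) gives $\lambda_0=\lambda_2=1/4$. Hence $S=2\ln2$, as in Ref. [3]. Related three-term recursions were used in Ref. [9] for the norm and the correlation functions of this state. That work also located the peak of the block spin described below, but it did not treat entanglement.

### C. Comparison of the two singlets

The two singlets are entangled in very different ways. On the antiferromagnetic side, the leading Schmidt multiplet has spin $0$ or $1/2$ for every block. Moreover, all entropies are continuous on $0\le\alpha<1/2$, because the ground state is nondegenerate there.

At $\alpha=-1/4$, the weight concentrates instead near block spin $(N/2\pi)\sin\theta$, with a spread of order $\sqrt N$. The multiplet dimension contributes $\ln N$ to Eq. (23), and the spread contributes the remaining $\frac12\ln N$.

## V. Comments on open chains

An open chain is Eq. (2) with $u_N=v_N=v_1=0$. Assume that (3) is strict on bonds $1,\dots,N-1$. Theorem 1 then gives a unique singlet ground state.

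More can be said, because twisting the absent bond $N$ has no effect. By Eq. (7) and part (i) of the Lemma, *each* of the four sectors has a nondegenerate lowest level.

Scale all $v_i$ continuously to zero. Condition (3) is preserved, so the total spin of each of these levels stays constant. A sector $c\ne0$ contains no singlet and meets every multiplet with $S_T\ge1$. At $v_i=0$, the Lieb–Mattis theorem [2] says that the lowest energy $E(S_T)$ at total spin $S_T$ increases strictly with $S_T$. The lowest level of sector $c$ therefore has spin 1, both there and at the original couplings. Hence

$$
E(0)<E(1)<E(S_T)\qquad\text{for all }S_T\ge2,
\tag{24}
$$

and the level $E(1)$ is a single triplet.

To obtain an open chain of odd length $N-1$, also set $u_{N-1}=v_{N-1}=0$, which frees spin $N$. Part (i) of the Lemma still applies in all four sectors, so the ground level is at most fourfold degenerate. The free spin accounts for a factor of two. The ground state of the odd chain is therefore a single spin-1/2 doublet.

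## VI. Conclusions

The nondegenerate singlet of the four-spin ring persists for every even $N$ on the whole interval $0\le\alpha<1/2$. It has a fixed momentum, an exact sign rule, and a leading Schmidt multiplet of minimal spin. In particular, the dimerization transition found numerically at $\alpha\approx0.2411$ [12] is not accompanied by a ground-state level crossing at any even length. Together with Refs. [5–10], this fixes the spin, momentum and degeneracy of the ground state for all $-1/4\le\alpha\le1/2$.

At $\alpha=-1/4$, the Schmidt spectrum of every block is now known in closed form. The conjecture of Ref. [4] on this state also holds.

We have not proved that the ground state remains a singlet for all $\alpha>1/2$ or all $\alpha<-1/4$. The ordering of $E(S_T)$ for all $S_T$, and the entanglement between the two sublattices for general $N$, are also left open.

## Appendix A: The dimer basis

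A two-spin singlet is fixed by all $g^\mu$ on its bond. Hence $|D\rangle$ is fixed by every odd-bond operator and, by Eq. (6), by every $U^\mu$. Equation (9) now follows from Eq. (4), with $a_0\equiv a_n$. Equation (6) also gives $|a+(\mu,\dots,\mu)\rangle=U^\mu|a\rangle=|a\rangle$.

Labels that do not differ by a constant have different lists $(a_{j-1}+a_j)_j$. The corresponding vectors have different odd-bond eigenvalues and are orthogonal. There are $4^{n-1}$ of them. This is the dimension of sector 0, since the operators $\sigma_1^c$ map the four sectors onto one another.

In $|D\rangle$, write each singlet as $(|\!\uparrow\downarrow\rangle-|\!\downarrow\uparrow\rangle)/\sqrt2$ with the odd site first. Then $|D'\rangle=(-1)^nT|D\rangle$ follows the same convention. The two states share only the two Néel configurations, each contributing $2^{-n}$ to the overlap. Thus $\eta=2^{1-n}$.

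The singlet projector on bond $i$ is $\frac14\sum_{\mu\in G}g_i^\mu$. Applying the product of these projectors over the even bonds to $|D\rangle$ gives

$$
\eta\,|D'\rangle=4^{-n}\sum_{a\in G^n}|a\rangle ,
$$

so $|D'\rangle$ has positive components.

Finally, $\mathbf S_{i-1}\cdot\mathbf S_{i+1}=\frac14\sum_{\mu\neq0}g_{i-1}^\mu g_i^\mu$. In each term, one of the two commuting factors fixes $|D\rangle$ and the other fixes $|D'\rangle$. Hence $\langle D'|K_2|D\rangle=3N\eta/4$. Equation (9) gives $\langle D|K_2|D\rangle=0$, and translation gives the same for $|D'\rangle$. Equation (12) follows.

## Appendix B: The large-$N$ limit

Put $k=m+1$, $\ell'=N-\ell$ and $P_k=k\lambda_{k-1}$. Then

$$
S(\ell)=-\sum_kP_k\ln P_k+\sum_kP_k\ln k .
\tag{B1}
$$

Write $\tan t=\sum_jc_jt^j$, where $c_j>0$ for odd $j$ and $c_j=0$ for even $j$. Define a random variable $Y$ by

$$
\Pr(Y=j)=\frac{c_j(\theta/2)^j}{\tan(\theta/2)} .
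$$

Its mean is $\bar Y=\theta/\sin\theta$, and its variance is $\bar Y^2A(\theta)/\theta$. Define $Y'$ in the same way with $\pi-\theta$ in place of $\theta$. Let $\Sigma_k$ and $\Sigma'_k$ be sums of $k$ independent copies of $Y$ and of $Y'$.

By Eq. (21), $r_\ell(k-1)$ is $(\ell+1)!/k$ times the coefficient of $t^{\ell+1}$ in $\tan^kt$. Since $\tan\frac\theta2\,\tan\frac{\pi-\theta}2=1$, the probabilities $P_k$ are proportional to

$$
W_k=\frac1k\,\Pr(\Sigma_k=\ell+1)\,\Pr(\Sigma'_k=\ell'+1).
\tag{B2}
$$

Set $k_*=N\sin\theta/\pi$ and $\xi=(k-k_*)/\sqrt N$. Then $\ell+1=k_*\bar Y+O(1)$ and $\ell'+1=k_*\bar Y'+O(1)$. Below, $C$ denotes positive constants depending only on $\theta$.

*Central region.* The local limit theorem for lattice variables of span 2 and finite variance [19] states that

$$
\Pr(\Sigma_k=L)=\frac{2}{\sqrt{2\pi k\,{\rm Var}\,Y}}\left[\exp\Big(-\frac{(L-k\bar Y)^2}{2k\,{\rm Var}\,Y}\Big)+o(1)\right]
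$$

as $k\to\infty$, uniformly in $L\equiv k\pmod2$. For bounded $\xi$ and $k\equiv\ell+1\pmod2$, it gives $N^2W_k=Ce^{-\xi^2/2V}+o(1)$, where

$$
\frac1V=\frac{\pi}{\sin\theta}\left[\frac{\theta}{A(\theta)}+\frac{\pi-\theta}{A(\pi-\theta)}\right]
=\frac{\pi^2}{A(\theta)A(\pi-\theta)} .
\tag{B3}
$$

*Tails.* The same theorem gives $\sup_L\Pr(\Sigma_k=L)\le C/\sqrt k$. If $\Sigma_k=L$, one of the two halves of the sum deviates from its mean by at least $|L-k\bar Y|/2$. Apply Chebyshev's inequality to that half and the supremum bound to the other. Together with the supremum bound for the whole sum, this yields

$$
\Pr(\Sigma_k=L)\le \frac{C\,k^{-1/2}}{1+(L-k\bar Y)^2/k}.
$$

The same estimate holds for $\Sigma_k'$. Therefore, for all $k\ge1$,

$$
W_k\le\frac{C}{[k+(k-k_*)^2]^2}\le\frac{C}{N^2(1+\xi^2)^2}.
\tag{B4}
$$

The last step follows by treating $k\ge k_*/2$ and $k<k_*/2$ separately.

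*Entropy.* The allowed values of $\xi$ have spacing $2/\sqrt N$. By the two estimates, $\frac12\sqrt N\,P_k$ converges locally uniformly to the centered Gaussian density of variance $V$, and it is bounded by $C(1+\xi^2)^{-2}$. Since $|y\ln y|\le C(y^{3/4}+y^2)$, dominated convergence applies to the first sum in Eq. (B1):

$$
-\sum_kP_k\ln P_k=\ln\frac{\sqrt N}{2}+\frac12\ln(2\pi eV)+o(1).
$$

For $k\ge k_*/2$ we have $|\ln(k/k_*)|\le C|\xi|/\sqrt N$. The values $k<k_*/2$ have total probability $O(N^{-3/2})$, and there $|\ln(k/k_*)|\le\ln N$. Thus $\sum_kP_k\ln k=\ln k_*+o(1)$. Adding the two sums gives Eq. (23).
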